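# Automatic continuity for actions and unitary representations of diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a connected $n$-manifold, and let $1\le r\le\infty$ with $r\ne n+1$. We prove that every action of the abstract group $\mathrm{Diff}^r_c(M)$ by homeomorphisms of a manifold is continuous. This settles a problem left open by Chen and Mann and extends Hurtado's theorem, in which both source and target are $C^\infty$. We also prove that every unitary representation of this group on a separable Hilbert space is continuous. As an application, a nontrivial homomorphism between diffeomorphism groups can neither lower the dimension nor raise the regularity.

## 1. Introduction

Manifolds are Hausdorff and second countable. Throughout, $M$ is a connected smooth manifold without boundary, of dimension $n\ge1$, and $r\in\{1,2,\dots,\infty\}$.

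For compact $K\subset M$, the $C^r$ diffeomorphisms supported in $K$ form a locally path connected Polish group in the $C^r$ topology. Let $G_K$ be its identity component, which is an open subgroup. For open $U\subset M$ put
$$G(U)=\bigcup_{K\subset U}G_K,\qquad G=G(M)=\mathrm{Diff}^r_c(M).$$
We call a homomorphism defined on $G$ *continuous* if it is continuous on every $G_K$. This is called weak continuity in [Hu, CM]. For closed $M$ it is ordinary continuity on $\mathrm{Diff}^r_0(M)$.

### Previous results

Every homomorphism from the homeomorphism group of a compact manifold to a separable group is continuous. This is due to Rosendal and Solecki [RSo] in dimension one, Rosendal [Ro] in dimension two, and Mann [Ma2] in general.

Much less was known for diffeomorphism groups. Mann [Ma1] treated homomorphisms to diffeomorphism groups of one-manifolds, under restrictions on the regularities. Hurtado [Hu] proved that every homomorphism $\mathrm{Diff}^\infty_c(M)\to\mathrm{Diff}^\infty_c(N)$ is continuous. He deduced that $\dim N\ge\dim M$ if the homomorphism is nontrivial, answering a question of Ghys [Gh].

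Chen and Mann [CM] developed a structure theory for *continuous* actions of $\mathrm{Diff}^r_c(M)$. They record in [CM, §1.2] that automatic continuity remains open both for actions of $C^r$ diffeomorphism groups and for actions of smooth diffeomorphism groups in lower regularity. They therefore assume it.

### New results

We use the following hypothesis.

**(P)** The group $\mathrm{Diff}^r_c(\mathbb R^n)$ is perfect.

By Mather [Mat] and Thurston [Th], **(P) holds whenever $r\ne n+1$**. By Epstein [Ep], it implies that $\mathrm{Diff}^r_c(\mathbb R^n)$ is simple.

**Theorem A.** *Assume (P). Let $H$ be a Polish group acting faithfully and continuously on a separable metrizable space of finite covering dimension. Then every homomorphism $\mathrm{Diff}^r_c(M)\to H$ is continuous.*

*In particular, this holds for $H=\mathrm{Homeo}(N)$ and $H=\mathrm{Diff}^q(N)$, where $1\le q\le\infty$ and $N$ is a manifold of any dimension, possibly noncompact or with boundary.*

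**Theorem B.** *Assume (P). Every unitary representation of $\mathrm{Diff}^r_c(M)$ on a separable Hilbert space is continuous for the strong operator topology.*

To our knowledge, Theorem B is new even for $\mathrm{Diff}^\infty_+(S^1)$.

Hypothesis (P) is necessary. If it fails, then $\mathrm{Diff}^r_c(\mathbb R^n)$ has a nontrivial homomorphism to the circle group. This kills the dense perfect subgroup $\mathrm{Diff}^\infty_c(\mathbb R^n)$, so it is discontinuous. Thus, for $r=n+1$, the conclusion of either theorem for all $M$ is equivalent to a positive answer to Mather's perfectness problem.

**Corollary C.** *Let $r\ne n+1$ and $q\in\{0,1,\dots,\infty\}$, with $\mathrm{Diff}^0=\mathrm{Homeo}$. If there is a nontrivial homomorphism $\mathrm{Diff}^r_c(M)\to\mathrm{Diff}^q(N)$, then $\dim N\ge\dim M$ and $q\le r$.*

For one-manifolds, the regularity bound is due to Mann [Ma1] and Kim and Koberda [KK]. For critical regularity of finitely generated groups in higher dimensions, see Escayola and Nyberg-Brodda [EN]. Corollary C places no restriction on $N$.

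Theorem A also removes the continuity hypothesis from the results of [CM] on actions on manifolds, for $r\ne n+1$. For example, Chen and Mann prove that the restriction map below has no continuous section for any $r\ge1$. Theorem A then answers Ghys's extension problem in finite regularity, outside the critical exponent.

**Corollary D.** *Let $W$ be a compact connected smooth manifold with nonempty connected boundary, and let $1\le r\le\infty$ with $r\ne\dim W$. Then $\mathrm{Diff}^r_0(W)\to\mathrm{Diff}^r_0(\partial W)$ has no group-theoretic section.*

We do not prove automatic continuity for arbitrary separable target groups.

### Method

The starting point is the key idea of [Ro]. One diagonalizes over infinitely many disjoint supports, and then uses a commutator to cancel the uncontrolled parts of the resulting maps. For homeomorphisms, one finishes by compressing large sets into small ones with maps close to the identity. This last step is impossible in the $C^1$ topology.

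Instead, we apply the idea to a group that measures discontinuity. We show that this group splits as a direct product over every partition of an interval, with uniformly small factors (§§3–4). Such a group cannot act nontrivially in finite dimension (§5). The unitary case needs a second diagonal argument, in which nested translation symmetries replace disjoint supports (§6).

## 2. Characteristic groups

Assume (P) from now on. Let $\pi:G\to H$ be a homomorphism to a Polish group. Fix a compatible left-invariant metric $d\le1$ on $H$, and put
$$\|h\|=d(h,1),\qquad \ell(g)=\|\pi(g)\|,\qquad \|E\|=\sup_{h\in E}\|h\|\quad(E\subset H).$$
The first two functions are subadditive and invariant under inversion. We write $x^y=yxy^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. For $s\in H$ and $g\in G$, we abbreviate $s^{\pi(g)}$ to $s^g$.

We use two elementary facts repeatedly.

* For every $\varepsilon>0$, an uncountable indexed family in $H$ has two members, with different indices, at distance less than $\varepsilon$.
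* If elements $g_1,g_2,\dots$ of a Polish group are chosen successively, each sufficiently close to $1$, then all their ordered subproducts converge. Indeed, there are only finitely many partial products at each stage, so one can make them Cauchy for a complete metric.

Define
$$S_K=\{s\in H: s=\lim\pi(g_k)\text{ for some sequence }g_k\to1\text{ in }G_K\}.$$
This is Rosendal's *characteristic group* of $\pi|_{G_K}$. It is a closed normal subgroup of $\overline{\pi(G_K)}$, and the induced homomorphism $G_K\to\overline{\pi(G_K)}/S_K$ is continuous [RSu, §2]. Hence, for each $\varepsilon>0$, every $g\in G_K$ sufficiently close to $1$ satisfies
$$\pi(g)=os=s'o\quad\text{for some }s,s'\in S_K\text{ and }\|o\|<\varepsilon.\tag{1}$$
In particular, $\pi$ is continuous on $G_K$ if and only if $S_K=1$.

For open $U$, let $S(U)$ be the closure of $\bigcup_{K\subset U}S_K$. It is a closed subgroup of $\overline{\pi(G(U))}$, and $S(U)^g=S(gU)$. If $U\cap V=\emptyset$, then $S(U)$ commutes with $S(V)$ and with $\pi(G(V))$. If $U$ lies in a compact set $K$, then every $s\in S(U)$ has the form
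$$s=\lim\pi(g_k),\qquad g_k\in G(U),\quad g_k\to1\text{ in }G_K.\tag{2}$$

**Lemma 2.1.** *$S(U\cup V)\subset\overline{S(U)S(V)}$. In particular, $\|S(U\cup V)\|\le\|S(U)\|+\|S(V)\|$.*

*Proof.* Let $K\subset U\cup V$ be compact, and suppose that $g_k\to1$ in $G_K$ and $\pi(g_k)\to s$. Fix a Riemannian metric. For large $k$, write $g_k(x)=\exp_xY_k(x)$, with $Y_k\to0$ in $C^r$.

Choose a smooth function $\chi$, compactly supported in $U$, that equals $1$ on an open neighbourhood $O$ of $K\setminus V$. Put $a_k(x)=\exp_x(\chi(x)Y_k(x))$ and $b_k=a_k^{-1}g_k$. Then $a_k\to1$ in $G_{\operatorname{supp}\chi}$ and $b_k\to1$ in $G_{K\setminus O}$. By (1),
$$\pi(g_k)=o_ks_ks_k'o_k',\qquad s_k\in S(U),\quad s_k'\in S(V),\quad o_k,o_k'\to1.$$
Thus $s_ks_k'\to s$. ∎

Consequently, to prove that $\pi$ is continuous, it suffices to show that every point of $M$ has a neighbourhood $U$ with $S(U)=1$.

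The factorization $g_k=a_kb_k$ and the connectedness of $G_K$ also give the usual *fragmentation property*: $G(\bigcup U_i)$ is generated by the groups $G(U_i)$.

## 3. Disjoint supports force smallness

For compact $K$, put
$$\kappa(K)=\inf_{\mathcal V}\ \sup_{a,b\in\mathcal V}\ell([a,b]),$$
where $\mathcal V$ ranges over the identity neighbourhoods of $G_K$. The next lemma is our version of the argument in [Ro].

**Lemma 3.1.** *If $K_1,K_2,\dots$ are pairwise disjoint compact subsets of a compact set $K$, then $\kappa(K_i)\to0$.*

*Proof.* Suppose not. After passing to a subsequence, we find $\varepsilon>0$ and $a_i,b_i\in G_{K_i}$ with $\ell([a_i,b_i])>4\varepsilon$. We may take them so close to $1$ that
$$a_B=\prod_{i\in B}a_i,\qquad b_B=\prod_{i\in B}b_i$$
converge in $G_K$ for all $B\subset\mathbb N$.

For infinite $A\subset\mathbb N$, call $i$ *$A$-good* if $\ell(a_iz)<\varepsilon$ for some $z$ in the group generated by the $a_B$ with $B\subset A\cap(i,\infty)$.

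Every infinite $A$ contains an $A$-good index. Indeed, there are distinct $B,B'\subset A$ with $\ell(a_{B'}^{-1}a_B)<\varepsilon$. The least element of their symmetric difference is $A$-good.

Next, there is an infinite $A$ such that every $i\in A$ is $A'$-good for every infinite $A'\subset A$. Otherwise, starting from $A_0=\mathbb N$, we could choose $i_k\in A_k$ and an infinite set $A_{k+1}\subset A_k\cap(i_k,\infty)$ such that $i_k$ is not $A_{k+1}$-good. Then $I=\{i_0,i_1,\dots\}$ would contain no $I$-good index.

Repeat this argument inside $A$ for the sequence $(b_i)$. We obtain an infinite set with the stated property for both sequences. Choose an index $i$ in it and two disjoint infinite subsets of it. Using one subset for each sequence, we get $z,z'$ with
$$\ell(a_iz)<\varepsilon,\qquad \ell(b_iz')<\varepsilon,$$
where $z$ and $z'$ commute with each other and with $a_i,b_i$. Then $[a_i,b_i]=[a_iz,b_iz']$ has length less than $4\varepsilon$, a contradiction. ∎

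To pass from commutators to all of $S(U)$, we use only abstract simplicity. No quantitative form of perfectness is needed.

A *polycell* is a finite union of pairwise disjoint, relatively compact open sets, each diffeomorphic to $\mathbb R^n$. A *flow element* of $G(V)$ is the time-one map of a continuous one-parameter subgroup of some $G_L$, with $L\subset V$.

If $V$ is a polycell, then $G(V)$ is a finite product of copies of the simple group $\mathrm{Diff}^r_c(\mathbb R^n)$. It is therefore perfect and generated by flow elements.

**Lemma 3.2.** *Let $V$ be a polycell. The finite products of commutators $[\pi(\varphi),s]$, with $s\in S(V)$ and $\varphi$ a flow element of $G(V)$, are dense in $S(V)$.*

*Proof.* Let $R\subset S(V)$ be the closure of the set of these products. The identities
$$[gh,s]=[g,s^h][h,s],\qquad [g,s]^{-1}=[g^{-1},s^g]$$
show that $R$ is the closed subgroup generated by all $[\pi(g),s]$, with $g\in G(V)$ and $s\in S(V)$. Thus $R$ is normal in $H_V=\overline{\pi(G(V))}$, and $S(V)/R$ is central in the Polish group $H_V/R$.

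Let $\bar\pi:G(V)\to H_V/R$ be the induced homomorphism. Central factors do not affect commutators. Hence (1) shows that $(a,b)\mapsto\bar\pi([a,b])$ is continuous on $G_L\times G_L$ for every compact $L\subset V$.

Fix such an $L$ and a compact exhaustion $L\subset L_1\subset L_2\subset\cdots$ of $V$. Let $w_k$ be the word $[x_1,x_2]\cdots[x_{2k-1},x_{2k}]$. By perfectness, the graph of $\bar\pi|_{G_L}$ equals
$$\bigcup_{j,k}\Big\{\big(w_k(x),\bar\pi(w_k(x))\big):x\in G_{L_j}^{2k},\ w_k(x)\in G_L\Big\}.$$
This set is analytic. A map between Polish spaces with analytic graph is Borel, and a Borel homomorphism of Polish groups is continuous [Ke, 14.12 and 9.10]. So $\bar\pi|_{G_L}$ is continuous, which gives $S_L\subset R$. ∎

**Lemma 3.3.** *For every polycell $U$,*
$$\|S(U)\|\le3\sup_{K\subset U}\kappa(K).$$

*Proof.* We first record an identity valid in any group:
$$[F^m,b]=[F,u][u,b],\qquad\text{where }u=b^{F^{m-1}}\cdots b^Fb.\tag{3}$$
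It follows from $u^F=b^{F^m}ub^{-1}$. For fixed $F$ and $m$, the element $u$ tends to $1$ as $b$ does.

Identify each component of $U$ with $\mathbb R^n$. Let $V$ be the union of the open balls of radius $\rho$ about the origins. It suffices to bound $\|S(V)\|$ for every $\rho$.

In each component take the vector field $\chi\,\partial_1$, where $\chi\ge0$ is smooth, compactly supported, and equal to $3\rho$ on the ball of radius $10\rho$. Let $\Delta$ be the time-one map. The first coordinate never decreases along the flow, and it exceeds $2\rho$ on $\Delta V$. Hence the sets $\Delta^jV$, $j\ge0$, are pairwise disjoint.

Choose a compact $K\subset U$ containing $V$ and the support of this field. Let $c>\kappa(K)$. Choose an identity neighbourhood $\mathcal V\subset G_K$ such that $\ell([a,b])<c$ for all $a,b\in\mathcal V$.

*Claim.* For each $k$ there is an identity neighbourhood $\mathcal V_k\subset G_K$ such that every product of $k$ commutators of elements of $\mathcal V_k\cap G(V)$ has length less than $3c$.

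We use the displacement trick of Burago, Ivanov and Polterovich [BIP]; see also [HRT]. Let $g_j=[a_j,b_j]$, with $a_j,b_j\in G(V)$, and put $\psi=\prod_{j=1}^k(g_j\cdots g_k)^{\Delta^{j-1}}$. Checking on each set $\Delta^jV$ gives
$$g_1\cdots g_k=[\psi,\Delta]\,\Big[\prod_{j=1}^ka_j^{\Delta^j},\ \prod_{j=1}^kb_j^{\Delta^j}\Big].$$
Write $\Delta=F^m$ with $F\in\mathcal V$, and apply (3) to $[\psi,\Delta]^{-1}=[F^m,\psi]$. If all $a_j,b_j$ are close enough to $1$, the right side becomes a product of three commutators of elements of $\mathcal V$. This proves the claim.

Now consider a product $s=\prod_{j=1}^k[\pi(\varphi_j),s_j]$ as in Lemma 3.2. Write each $\varphi_j$ as a power of an element of $\mathcal V_{2k}\cap G(V)$. Write $s_j=\lim_i\pi(g_{j,i})$ as in (2).

For large $i$, identity (3) expresses $\prod_j[\varphi_j,g_{j,i}]$ as a product of $2k$ commutators of elements of $\mathcal V_{2k}\cap G(V)$. So $\|s\|\le3c$ by the claim. Lemma 3.2 now gives $\|S(V)\|\le3c$. ∎

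Lemmas 3.1 and 3.3 together give the following.

**Proposition 3.4.** *If $U_1,U_2,\dots$ are pairwise disjoint polycells in a fixed compact set, then $\|S(U_i)\|\to0$.*

## 4. A product decomposition

Let $\Sigma=S^{n-1}$ if $n\ge2$, and let $\Sigma$ be a point if $n=1$. Fix a smooth open embedding $\mathbb R\times\Sigma\subset M$. Every point of $M$ lies in $(0,1)\times\Sigma$ for some such embedding.

Let $\mathcal A$ be the ring of finite unions of bounded intervals $[a,b)$. For $A\in\mathcal A$, put
$$\hat A=\operatorname{int}(A)\times\Sigma,\qquad T_A=S(\hat A).$$
Put $J=[0,2)$ and $T=T_J$. **To prove that $\pi$ is continuous, it suffices to prove $T_{[0,1)}=1$.**

Each $\hat A$ is a union of two polycells. Proposition 3.4 and Lemma 2.1 therefore give
$$\|T_{A_i}\|\to0\quad\text{for pairwise disjoint, uniformly bounded }A_i\in\mathcal A.\tag{4}$$

Let $\tau_t$ be the flow of a smooth compactly supported vector field that equals the unit field in the $\mathbb R$ direction on $[-2,4]\times\Sigma$. Applying separability to the families $(\pi(\tau_t))_{0<t<\delta}$ and taking differences, we obtain:
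$$\text{for every }\delta>0\text{ there is }t\in(0,\delta)\text{ with }\ell(\tau_t)<\delta.\tag{5}$$

**Lemma 4.1.**

(a) *For intervals $I\subset[-1,3]$, we have $\|T_I\|\to0$ uniformly as the length of $I$ tends to $0$.*

(b) *Suppose that $K$ is compact, $V$ is open, and $K\subset V\cup(Z\times\Sigma)$ for a finite set $Z\subset[0,2]$. Then $S_K\subset S(V)$.*

*Proof.* (a) Fix $x\in[-1,3]$. By (5), choose a strictly decreasing sequence $t_k\to0$ with $\ell(\tau_{t_k})\to0$. Choose intervals $I_k$ centred at $x$, so short that the sets $I_k+t_k$ are pairwise disjoint. By (4),
$$\|T_{I_k}\|\le\|T_{I_k+t_k}\|+2\ell(\tau_{t_k})\to0.$$
Uniformity follows from the Lebesgue number lemma.

(b) Put $Z_\delta=\bigcup_{z\in Z}[z-\delta,z+\delta)$. Lemma 2.1 gives $S_K\subset\overline{S(V)T_{Z_\delta}}$. Together with (a), it also gives $\|T_{Z_\delta}\|\to0$ as $\delta\to0$. Since $S(V)$ is closed, the result follows. ∎

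**Proposition 4.2.** *If an interval $I\subset J$ is partitioned into half-open intervals $I_1,\dots,I_m$, then multiplication*
$$T_{I_1}\times\cdots\times T_{I_m}\to T_I$$
*is an isomorphism of topological groups.*

*Proof.* By induction, it suffices to treat $I_1=[a,t)$ and $I_2=[t,b)$. The two factors commute, so multiplication is a continuous homomorphism. Its image is dense by Lemmas 4.1(b) and 2.1.

Suppose that $u_kv_k\to1$, with $u_k\in T_{I_1}$ and $v_k\in T_{I_2}$. Given $\varepsilon>0$, choose $\delta$ with $\|T_{[t-\delta,t)}\|<\varepsilon$. Choose $f\in G((a-1,t)\times\Sigma)$ that maps $(a,t)\times\Sigma$ into $(t-\delta,t)\times\Sigma$. Since $\pi(f)$ commutes with $v_k$,
$$u_k^f\,u_k^{-1}=(u_kv_k)^f(u_kv_k)^{-1}\to1.$$
But $\|u_k^f\|<\varepsilon$, so $\limsup\|u_k\|\le\varepsilon$. Hence $u_k\to1$, and then $v_k\to1$.

Multiplication is therefore a topological embedding. Its image is a Polish subgroup, hence closed, and so equals $T_I$. ∎

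Let $A\in\mathcal A$ with $A\subset J$. Partition $J$ into intervals so that $A$ is a union of pieces. By Lemmas 4.1(b) and 2.1, $T_A$ is the product of the corresponding factors. Thus
$$T=T_A\times T_{J\setminus A}.$$
Write $s\mapsto s|_A$ for the projection onto the first factor. It is a continuous homomorphism. For fixed $s$, the elements $s|_A$ commute with one another. Uniqueness of the decomposition gives
$$(s|_A)^{\tau_t}=(s^{\tau_t})|_{A+t}\qquad(s\in T_{[0,1)},\ A\subset[0,1),\ 0<t<1).\tag{6}$$

**Corollary 4.3.** *For an interval $I=[a,b)\subset J$, the group $T_I$ is path connected, and every continuous homomorphism from $T_I$ to a compact Hausdorff group is trivial.*

*Proof.* For $s\in T_I$, the path $t\mapsto s|_{[a,t)}$ joins $1$ to $s$. It is continuous by Lemma 4.1(a).

For the second assertion, the Peter–Weyl theorem reduces us to homomorphisms into $U(m)$. This group has an identity neighbourhood containing no nontrivial subgroup. A continuous homomorphism therefore kills $T_{I'}$ for all sufficiently short $I'\subset I$, and these subgroups generate $T_I$. ∎

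## 5. Proof of Theorem A

Let $H$ act faithfully and continuously on a finite-dimensional separable metric space $X$.

We use a standard fact of dimension theory: *if a continuous map $[0,1]^m\to X$ sends each pair of opposite faces to disjoint sets, then $\dim X\ge m$.* Indeed, if $\dim X<m$, these $m$ pairs of compact sets have closed separators with empty intersection. Their preimages would separate the opposite faces of the cube and have empty intersection, which is impossible [En, §§1.7–1.8].

Suppose that $T$ moves a point $x\in X$. Call an interval $I\subset J$ *active* if $T_I$ moves $x$.

**Step 1.** *Every active interval contains two disjoint, arbitrarily short active intervals.*

Take $s\in T_I$ with $sx\ne x$. By Lemma 4.1(a), every piece $I'$ of a sufficiently fine partition of $I$ satisfies $sx\notin T_{I'}x$. If at most one piece were active, Proposition 4.2 would give $sx=(s|_{I'})x$ for some piece $I'$. So at least two pieces are active.

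**Step 2.** *If $I$ is active and $C\subset H$ is a compact set commuting elementwise with $T_I$, then $T_Ix\not\subset Cx$.*

Suppose otherwise. Then $Y=\overline{T_Ix}\subset Cx$ is compact and $T_I$-invariant. We claim that $T_I$ acts equicontinuously on $Y$.

If not, there are $s_k\in T_I$ and points $c_kx,c_k'x\in Y$, with $c_k,c_k'\in C$, whose mutual distance tends to $0$ while their images under $s_k$ stay a definite distance apart. Pass to a subsequence along which $c_k\to c$, $c_k'\to c'$ and $s_kx\to z$. Then $cx=c'x$. Applying $s_k$ gives $cs_kx=c's_kx$, so $cz=c'z$. But
$$s_kc_kx=c_ks_kx\to cz,\qquad s_kc_k'x=c_k's_kx\to c'z,$$
a contradiction.

By Arzelà–Ascoli, the continuous homomorphism $T_I\to\mathrm{Homeo}(Y)$ takes values in a compact group. It is trivial by Corollary 4.3. This contradicts the activity of $I$.

**Step 3.** For each $m\ge0$, we construct an active interval $J_m$ and a continuous map $p_m:[0,1]^m\to T_{J\setminus J_m}$ such that $u\mapsto p_m(u)x$ sends opposite faces to disjoint sets.

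Start with $J_0=J$ and $p_0=1$. Given $J_m$ and $p_m$, let $\eta>0$ be a lower bound for the distances between the images of opposite faces. By Step 1, choose disjoint active intervals $I,J_{m+1}\subset J_m$. By Lemma 4.1(a), we can take $I$ so short that $T_I$ moves every point of the compact set $p_m([0,1]^m)x$ by less than $\eta/2$.

The compact set
$$C=\{p_m(v)^{-1}p_m(u):u,v\in[0,1]^m\}$$
commutes with $T_I$. By Step 2, there is $s\in T_I$ with $sx\notin Cx$. Take a path $\gamma$ from $1$ to $s$ in $T_I$, and put
$$p_{m+1}(u,t)=\gamma(t)p_m(u).$$
The first $m$ pairs of faces still have disjoint images, by the choice of $I$. For the last pair, an equality $p_m(u)x=sp_m(v)x$ would give $sx\in Cx$. This completes the induction.

It follows that $\dim X\ge m$ for all $m$, a contradiction. Hence $T$ acts trivially on $X$. By faithfulness $T=1$, so $\pi$ is continuous. ∎

## 6. Proof of Theorem B

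The product structure alone does not exclude unitary representations. For example, the group of measurable functions $J\to U(1)$ has this structure and acts faithfully on $L^2(J)$. We must use again that $T$ comes from a homomorphism defined on all of $G$.

In this section, all subsets of $J$ that we consider belong to $\mathcal A$. Consider the following equicontinuity condition.

**(EQ)** If $u_k\to1$ in $T$, then $u_k|_{A_k}\to1$ for every sequence of sets $A_k\subset J$.

Theorem B follows from the next two propositions.

**Proposition 6.1.** *For any Polish group $H$, condition (EQ) implies $T_{[0,1)}=1$.*

*Proof.* Suppose that $1\ne s\in T_{[0,1)}$.

**Step 1: an element with nested symmetries.** We choose positive numbers $t_k$ and nonempty sets $D_k$ recursively, starting with $D_0=[0,1)$. Given $D_{k-1}$ and a small $t_k$, let $D_k$ be the union of the intervals
$$[a+2jt_k,\ a+(2j+1)t_k),$$
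where $[a,b)$ is a component of $D_{k-1}$, $j\ge0$, and $a+(2j+2)t_k\le b$. Then
$$D_{k-1}=D_k\sqcup(D_k+t_k)\sqcup R_k,$$
where $R_k$ consists of at most one interval, of length less than $2t_k$, in each component of $D_{k-1}$.

Put $\theta_k=\tau_{t_k}$ and $\Lambda_k=\{\sum_{j\le k}\epsilon_jt_j:\epsilon_j\in\{0,1\}\}$. The sets $D_k+\lambda$, for $\lambda\in\Lambda_k$, are pairwise disjoint subsets of $D_0$. Hence
$$\Phi_k(u)=\prod_{\lambda\in\Lambda_k}u^{\tau_\lambda}$$
defines homomorphisms $T_{D_k}\to T_{D_0}$ and $G(\hat D_k)\to G(\hat D_0)$. In both cases,
$$\Phi_k(u)=\Phi_{k-1}(uu^{\theta_k})=\Phi_{k-1}(u)\,\Phi_{k-1}(u)^{\theta_k}.\tag{7}$$
In particular, the images decrease with $k$. The group $\Phi_k(T_{D_k})$ is closed, since it is defined by the equation $v=\Phi_k(v|_{D_k})$.

Put $s_k=\Phi_k(s|_{D_k})$. By (6) and (7),
$$s_{k-1}^{-1}s_k=\Phi_{k-1}\Big((s^{-1})|_{R_k}\cdot(s^{-1}s^{\theta_k})|_{D_k+t_k}\Big).$$
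With the earlier choices fixed, this tends to $1$ as $t_k$ and $\ell(\theta_k)$ tend to $0$, by Lemma 4.1(a) and (EQ). By (5), we can therefore make the choices so that $\ell(\theta_k)\to0$ and $s_k$ converges to some $\sigma\ne1$.

The element $\sigma$ lies in every $\Phi_k(T_{D_k})$. Put
$$A_k=D_k+\Lambda_{k-1},\qquad e_k=\Phi_{k-1}(\sigma|_{D_k}).$$
The sets $A_k$ and $A_k+t_k$ are disjoint, and (7) gives $\sigma=e_ke_k^{\theta_k}$. Thus $e_k=\sigma|_{A_k}$, so the $e_k$ commute with one another. With $c=\|\sigma\|/10$, we also get
$$\liminf\|e_k\|\ge5c.\tag{8}$$

**Step 2: separating the two halves.** Put $L=[0,1]\times\Sigma$, $L_k=\overline{A_k}\times\Sigma$ and $L_k'=\theta_kL_k$. Multiplication embeds $G_{L_k}\times G_{L_k'}$ as a closed topological subgroup of $G_L$, because the two factors are recovered by restricting a diffeomorphism to $L_k$ and $L_k'$. In particular,
$$E_k=\{pp^{\theta_k}:p\in G_{L_k}\}$$
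is a closed subgroup of $G_L$.

By (1) and Lemma 4.1(b), there is an identity neighbourhood $\mathcal U_k\subset G_L$ with the following property. If $y\in G_{L_k}$, $y'\in G_{L_k'}$ and $yy'\in\mathcal U_k$, then
$$\pi(y)=ou,\qquad\pi(y')=u'o',$$
with $u\in T_{A_k}$, $u'\in T_{A_k+t_k}$ and $\|o\|,\|o'\|<1/k$. Here $u=(uu')|_{A_k}$. So, along any sequence of such pairs with $k\to\infty$, (EQ) gives
$$\ell(yy')\to0\quad\Longrightarrow\quad\ell(y)\to0\ \text{ and }\ \ell(y')\to0.\tag{9}$$

**Step 3: choosing diffeomorphisms.** Take closed symmetric identity neighbourhoods $\mathcal W_k\subset G_L$ with $\mathcal W_k^3\subset\mathcal U_k$ and $\mathcal W_{k+1}^2\subset\mathcal W_k$.

By (2), there are elements $h_k\in\Phi_{k-1}(G(\hat D_k))$ arbitrarily close to $1$ with $\pi(h_k)$ arbitrarily close to $e_k$. Choose them recursively so that, for all $\alpha\in\{0,1\}^{\mathbb N}$:

1. $h_k\in\mathcal W_k$, and the product $x_\alpha=h_1^{\alpha_1}h_2^{\alpha_2}\cdots$ converges in $G_L$;
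2. $\|\pi(h_1^{\alpha_1}\cdots h_k^{\alpha_k})(e_1^{\alpha_1}\cdots e_k^{\alpha_k})^{-1}\|<c$;
3. $\ell(vh_kv^{-1})>\|e_k\|-3c$, where $v=h_1^{\alpha_1}\cdots h_{k-1}^{\alpha_{k-1}}$.

To see that this is possible, note that conditions 2 and 3 are finitely many open conditions on $\pi(h_k)$. Both hold when $\pi(h_k)$ is replaced by $e_k$. Condition 2 then reduces to the previous stage. For condition 3, the previous stage gives $\pi(v)=oz$, where $\|o\|<c$ and $z$ commutes with $e_k$.

We have $h_k\in G_{L_k}$, and (7) gives $h_j\in E_k$ for $j>k$. Hence every tail $h_{k+1}^{\alpha_{k+1}}h_{k+2}^{\alpha_{k+2}}\cdots$ lies in $E_k\cap\mathcal W_k$.

**Step 4: the diagonal argument.** The set of pairs $(\alpha,\pi(x_\alpha))$ is an uncountable subset of a separable metrizable space, so it has a non-isolated point. Thus there are a fixed $\alpha$ and a sequence of points $\beta\ne\alpha$ with
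$$\beta\to\alpha,\qquad\ell(x_\beta^{-1}x_\alpha)\to0.$$
Let $k$ be the first index at which $\alpha$ and $\beta$ differ, so that $k\to\infty$. Write
$$x_\alpha=v\,h_k^{\alpha_k}\,pp^{\theta_k},\qquad x_\beta=v\,h_k^{\beta_k}\,\tilde p\tilde p^{\theta_k},$$
with $v$ as in condition 3 and $p,\tilde p\in G_{L_k}$. Then
$$x_\beta^{-1}x_\alpha=(\tilde p^{-1}h_k^{\pm1}p)\,(\tilde p^{-1}p)^{\theta_k}\in\mathcal W_k^3\subset\mathcal U_k.$$
By (9) and $\ell(\theta_k)\to0$, both $\ell(\tilde p^{-1}h_k^{\pm1}p)$ and $\ell(\tilde p^{-1}p)$ tend to $0$. Hence $\ell(p^{-1}h_kp)\to0$.

Conjugation by the fixed element $\pi(x_\alpha)$ is continuous, and
$$x_\alpha(p^{-1}h_kp)x_\alpha^{-1}=vh_kv^{-1}.$$
Therefore $\ell(vh_kv^{-1})\to0$. This contradicts condition 3 and (8). ∎

The proof of the next proposition is inspired by Tsirelson's use of finite spectral sets in the theory of noises [Ts].

**Proposition 6.2.** *Condition (EQ) holds when $H$ is the unitary group of a separable Hilbert space, with the strong operator topology.*

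*Proof.* For $A\subset J$, let $P_A$ be the orthogonal projection onto the $T_A$-fixed vectors. It commutes with $T$, because $T_A$ is normal in $T$. It also belongs to the von Neumann algebra generated by $T$. So the projections $P_A$ commute with one another, and $P_{A\cup B}=P_AP_B$.

Fix a unit vector $\xi$. By Kolmogorov's extension theorem, there is a probability space with events $\Omega_A$ whose joint distributions are those of the projections $1-P_A$ in the state $\xi$. In particular, $\Omega_{A\cup B}=\Omega_A\cup\Omega_B$ almost surely.

The vector $P_A\xi$ is the point of least norm in the closed convex hull of $T_A\xi$. Hence
$$\mathbb P(\Omega_A)^{1/2}=\|\xi-P_A\xi\|\le\sup_{u\in T_A}\|u\xi-\xi\|,$$
where the norms are now those of the Hilbert space. By (4),
$$\mathbb P(\Omega_{A_i})\to0\quad\text{for pairwise disjoint }A_i\subset J.\tag{10}$$

For a finite partition $\mathcal P$ of $A$, put $\nu_{\mathcal P}=\sum_{C\in\mathcal P}1_{\Omega_C}$. These variables increase under refinement. Let $\nu(A)$ be their essential supremum, which is their almost sure limit along some refining sequence of partitions. Then $\nu(A\sqcup B)=\nu(A)+\nu(B)$ almost surely.

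*Claim.* $\nu(J)<\infty$ almost surely.

Suppose that the event $F=\{\nu(A)=\infty\}$ has probability greater than some $p>0$. Choose $\eta>0$ with $\mathbb P(F)>p+3\eta$, and choose $m$ with $(1-\eta)^m<\eta$. Take a partition $\mathcal P$ of $A$ with
$$\mathbb P\big(F\cap\{\nu_{\mathcal P}<m\}\big)<\eta.$$
Form a random set $A'$ by selecting each piece of $\mathcal P$ independently with probability $\eta$.

For almost every $\omega\in F$, some piece $C$ has $\nu(C)(\omega)=\infty$. So the chance that $\nu(A\setminus A')(\omega)<\infty$ is at most $\eta$. If also $\nu_{\mathcal P}(\omega)\ge m$, the chance that $\omega\notin\Omega_{A'}$ is less than $\eta$. By averaging, some choice of $A'$ satisfies
$$\mathbb P\big(\Omega_{A'}\cap\{\nu(A\setminus A')=\infty\}\big)>p.$$
We can now repeat the argument in $A\setminus A'$ with the same $p$. This produces infinitely many disjoint sets that contradict (10), and proves the claim.

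Given $\varepsilon>0$, fix a partition $\mathcal P$ of $J$ with $\mathbb P(\nu_{\mathcal P}\ne\nu(J))<\varepsilon$. Let $A\subset J$ be arbitrary. Consider the event that $\Omega_{C\cap A}$ and $\Omega_{C\setminus A}$ both occur for some $C\in\mathcal P$. On this event, refining $\mathcal P$ by $A$ increases the count. So the event has probability less than $\varepsilon$.

Decompose the Hilbert space into the joint eigenspaces of the finitely many projections $P_{C\cap A}$ and $P_{C\setminus A}$. These spaces are $T$-invariant. Those corresponding to the event above carry less than $\varepsilon$ of the squared norm of $\xi$.

On each remaining eigenspace, and for each $C$, one of $T_{C\cap A}$ and $T_{C\setminus A}$ acts trivially. For $u\in T$, the element $u|_A$ therefore acts there as a product of some of the $u|_C$. Applying Cauchy–Schwarz on each eigenspace and summing, we obtain
$$\|(u|_A-1)\xi\|^2\le4\varepsilon+|\mathcal P|\sum_{C\in\mathcal P}\|(u|_C-1)\xi\|^2.$$
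The right side does not depend on $A$, and it tends to $4\varepsilon$ as $u\to1$. Since $\varepsilon$ and $\xi$ were arbitrary, (EQ) follows. ∎

This completes the proof of Theorem B.

## 7. Proof of Corollary C

Let $G$ act nontrivially on $N$ by $C^q$ diffeomorphisms. Passing to the interior, we may assume that $N$ has no boundary. The action is continuous by Theorem A.

For $x\in N$, let $Z(x)$ be the closed set of points $p\in M$ such that $G(U)$ moves $x$ for every open neighbourhood $U$ of $p$. Then $Z(gx)=gZ(x)$. By fragmentation, $G(M\setminus Z(x))$ fixes $x$. Fix a point $x$ that is moved by $G$, so that $Z(x)\ne\emptyset$.

**The set $Z(x)$ is finite.** This is in essence part of the orbit classification of [CM]. We include a proof.

Let $U\cong\mathbb R^n$ be an open set meeting $Z(x)$. Let $C\subset\mathrm{Homeo}(N)$ be a compact set commuting with the action of $G(U)$. We claim that, for some compact $K\subset U$, there are elements $g\in G_K$ arbitrarily close to $1$ with $gx\notin Cx$.

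Otherwise, $G(U)$ is generated by a symmetric set of elements $g$ with $gx\in Cx$. The stabilizer $\Gamma$ of $x$ in $G(U)$ fixes $Cx$ pointwise, so $g^{-1}\Gamma g\subset\Gamma$ for these generators. Thus $\Gamma$ is a proper normal subgroup, and hence trivial. The orbit map then embeds cubes of every dimension from $G(U)$ into $N$, which is impossible.

Since $G_K$ is locally path connected, the claim provides paths $\gamma$ starting at $1$, staying arbitrarily close to $1$, and satisfying $\gamma(1)x\notin Cx$. Given $m$ disjoint sets $U$ as above, use one such path from each in the construction of §5, Step 3. This gives $m\le\dim N$. So $Z(x)$ is finite.

**Dimension.** Choose a chart $U\cong\mathbb R^n$ with $U\cap Z(x)=\{0\}$. For $g\in G(U)$ we have $Z(gx)\cap U=\{g(0)\}$, so $gx$ determines $g(0)$. Take a continuous family $g_v$ in some $G_K$, $K\subset U$, indexed by a closed $n$-ball and satisfying $g_v(0)=v$. Then $v\mapsto g_vx$ embeds that ball in $N$. Hence $\dim N\ge n$.

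**Regularity.** Suppose that $r<\infty$ and $q\ge r+1$. Let $e$ be the first coordinate vector. Let $\tau_t$ now be the flow of a smooth vector field, compactly supported in $U$, that equals $e$ on the ball of radius $2$.

A continuous action of a Lie group by $C^k$ diffeomorphisms is jointly $C^k$ [BM]. So the curve $\gamma(t)=\tau_tx$ is $C^{r+1}$. It is nonconstant, since $\tau_t$ moves $0$. As it is an orbit of a flow, $\gamma'(0)\ne0$.

Let $t_k=8^{-k}$. Let $\chi$ be a smooth function supported in the ball of radius $1/2$ and equal to $1$ on the ball of radius $1/4$. Put
$$Y(y)=\sum_{k\ge1}t_k^{r+1}\,\chi\Big(\frac{y-t_ke}{t_k}\Big)\,e.$$
The $k$th term has $C^r$ norm $O(t_k)$, so $Y$ is a compactly supported $C^r$ vector field. Let $f_u$ be its flow, and let $F$ be the diffeomorphism by which $f_1$ acts on $N$.

For $0\le u\le1$, the map $f_u$ is translation by $ut_k^{r+1}e$ near $t_ke$. The path
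$$u\mapsto\tau_{-t_k-ut_k^{r+1}}\,f_u\,\tau_{t_k}$$
therefore starts at $1$ and is the identity on a fixed neighbourhood of $0$. It lies in $G(U\setminus\{0\})$, which fixes $x$. Hence
$$F(\gamma(t_k))=\gamma(t_k+t_k^{r+1}).$$
The same argument, applied to $\tau_{-t}f_u\tau_t$, gives $F(\gamma(t))=\gamma(t)$ for $-1<t<0$.

In a chart at $x$, the function $F\circ\gamma-\gamma$ is thus $C^{r+1}$ near $0$ and vanishes for $t<0$. By Taylor's theorem it is $o(t^{r+1})$. But its value at $t_k$ is $t_k^{r+1}(\gamma'(0)+o(1))$. This contradiction proves $q\le r$. ∎
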